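\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[centering,margin=2.7cm]{geometry}
\usepackage{tikz-cd}
\usepackage{hyperref}

\newcommand{\sssec}{\subsubsection}
\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[subsubsection]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[subsubsection]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Bl}{Bl}
\DeclareMathOperator{\Sw}{Sw}
\DeclareMathOperator{\dimtot}{dimtot}
\DeclareMathOperator{\dt}{dt}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\Th}{Th}
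\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\RHom}{RHom}
\newcommand{\id}{\mathrm{id}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\RG}{\mathrm{R}\Gamma}
\newcommand{\uH}{\mathrm{H}}
\newcommand{\sHom}{\mathcal{H}om}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sU}{\mathsf{U}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\bbA}{\mathbb{A}}
\newcommand{\bbG}{\mathbb{G}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbV}{\mathbb{V}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\fm}{\mathfrak{m}}
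\newcommand{\tX}{\widetilde{X}}
\newcommand{\tZ}{\widetilde{Z}}
\newcommand{\xto}{\xrightarrow}

\title{A Kummer operator on vanishing cycles and Bloch conductor formula}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short proof of the generalized Bloch conductor formula, a theorem of
Beraldo--Pippi. Both sides are obtained as the trace of one endomorphism of
degree one of the $\ell$-adic vanishing cohomology.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The conductor formula conjectured by Bloch in \cite{bloch} computes the conductor
of a degenerating variety from its differential forms. Beraldo and Pippi proved it
in \cite{BP25}, in a version where only the singular locus has to be proper.
This paper gives a short proof of their theorem.

The argument stays inside ordinary $\ell$-adic cohomology. We let a Kummer class
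act on vanishing cycles and compute the trace of this action twice: once with a
Thom class, and once with the Steinberg relation.

\subsection{The generalized Bloch conductor formula}

\sssec{}
Throughout, $S=\Spec A$ is the spectrum of a complete discrete valuation ring
whose residue field $k$ is algebraically closed. We write $s$ and $\eta=\Spec K$
for the two points of $S$, $\pi$ for a uniformizer, and $I$ for the absolute
Galois group of $K$. The prime $\ell$ is invertible in $k$. There is no
restriction on the characteristics of $K$ and $k$.

\sssec{}\label{sssec:hyp}
All schemes are separated.\footnote{This is implicit in \cite{BP25}, where the
structure sheaf of the diagonal is a coherent sheaf on $X\times_SX$.}
Consider a flat morphism of finite type $p:X\to S$, with $X$ regular and
$X_\eta$ smooth. Let $Z\subseteq X_s$ be the reduced closed subscheme of points
where $p$ is not smooth, and assume that $Z$ is proper over $k$.

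\sssec{}
The complex $\Phi$ of vanishing cycles of $\bbQ_\ell$ is supported on $Z$. Its
cohomology $V:=\RG(X_s,\Phi)$ is a complex of representations of $I$, with
\emph{total dimension}
$$
  \dimtot(V):=\chi(V)+\Sw(V)
  =\sum_i(-1)^i\big(\dim \uH^i(V)+\Sw \uH^i(V)\big).
$$
If $X$ has pure relative dimension $d$, its \emph{Bloch number} is defined by the
localized Chern class of \cite[\S1]{bloch}:
$$
  \Bl(X/S):=(-1)^{d+1}\deg\big(c^X_{d+1,Z}(\Omega^1_{X/S})\cap[X]\big).
$$
In general one sums over the connected components.

\begin{mainthm}[Beraldo--Pippi]\label{thm:main}
For every $p:X\to S$ as in Section \ref{sssec:hyp},
$$
  \Bl(X/S)=-\chi\big(\uH^*(X_s,\Phi)\big)-\Sw\big(\uH^*(X_s,\Phi)\big).
$$
\end{mainthm}

For $p$ proper, the right-hand side is
$\chi(X_s)-\chi(X_{\bar\eta})-\Sw\uH^*(X_{\bar\eta},\bbQ_\ell)$, and the
statement is Bloch's conjecture. For $Z$ a point, it is the Deligne--Milnor
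formula, see \cite{orgogozo}.

\begin{rmk}
The main earlier results are the following.
\begin{itemize}
\item Deligne treated isolated singularities in equal characteristic
\cite[Exp.~XVI]{sga7}, and Bloch treated relative curves \cite{bloch}.
\item Kato--Saito \cite{KS} used logarithmic intersection theory and alterations
to settle the proper case when $(X_s)_{\mathrm{red}}$ has normal crossings.
\item For families over a curve over a perfect field, the formula follows from
the theory of characteristic cycles. See Saito \cite{saito21} for projective
families, and Abe \cite{abe} and Saito--Xiong--Yang \cite{SXY} for proper ones.
\item The only earlier proof of the full statement known to us is \cite{BP25}. It
extracts the formula from a categorical one, proved in \cite{BP24}, which in turn
rests on the non-commutative trace formalism of To\"en--Vezzosi \cite{TV} and on
the realizations of dg-categories of \cite{BRTV}.
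\end{itemize}
\end{rmk}

\subsection{Contents of this work}

\sssec{}
To explain the idea, suppose that $X=\{f=0\}$ is a hypersurface in a smooth
$S$-scheme $P$, and that $f$ agrees with $\pi$ to first order at the points of
$Z$. Since $P$ has no vanishing cycles, $V$ can be computed on $P\smallsetminus X$.
Cup product with the Kummer class of $f$ then gives a morphism
$\theta:V\to V[1]$. Its trace lies in $\uH^1(I,\bbQ_\ell(1))=\bbQ_\ell$, so it is
a number.

\sssec{}
A Lefschetz--Verdier argument writes this number as the degree of a class
supported on $Z$. That class is pulled back from a vector bundle, where it has to
be a multiple of the Thom class. Hence $\tr(\theta)$ is a universal multiple of
$\Bl(X/S)$.

\sssec{}
For the second computation, let $L/K$ be a large Galois extension, and let $g(t)$
be an Eisenstein polynomial for it, scaled so that $g(0)=\pi$. Both $f$ and $g$
agree with $\pi$ to first order. Therefore every member of the pencil
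$$
  (1-\lambda)f+\lambda g=0
$$
in $P\times_S\bbA^1_S$ is regular along $Z\times\{0\}$. By absolute purity we can
move from $\lambda=1$ to $\lambda=0$, and this replaces the Kummer class of $f$
by that of $g$. The latter acts on the cohomology of the affine line minus the
roots of $g$. The Steinberg relation shows that its matrix is given by the
valuations of the differences of the roots, that is, by the Swan character.

\sssec{}
A general $X$ is not a hypersurface, but near $Z$ it becomes one after passing to
an affine bundle. The only adjustment is that, in residue characteristic $q>0$,
we normalize $f^q$ instead of $f$.

The proof uses no dg-categories, no derived or logarithmic geometry, and no
earlier case of the formula. The results we quote are listed in Section
\ref{sssec:quoted}. We do not reprove the categorical statements of \cite{BP25}.

\begin{rmk}
Several ideas come from earlier work. Viewing the Bloch number as a trace on
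vanishing cycles is due to To\"en--Vezzosi \cite{TV}. Evaluating that trace by
comparing $X$ with $\Spec\cO_L$ is due to Beraldo--Pippi \cite{BP24}, and our
pencil takes the place of their Morita equivalence. The cone studied in Section
\ref{sec:trace} measures the failure of Saito's transversality \cite{saito22}. We
use it in the manner of the localized characteristic classes of Abbes--Saito
\cite{AS} and Yang--Zhao \cite{YZ}. The map $\loc$ of Section \ref{sssec:loc} is a
cohomological analogue of the localized intersection product of \cite{KS};
compare the description of Hochster's pairing by linking numbers in \cite{BvS}.
Finally, $\tr(\theta)$ is a first-order version of the variation of the
determinant of cohomology under Kummer twists, as in \cite{loeser,saito93}. We
are not aware of an earlier use of $\theta$, or of the pencil, for conductor
formulas.
\end{rmk}

\subsection{Outline}

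\begin{itemize}
\item Section \ref{sec:prelim} lists the standard inputs and defines the Kummer
operator attached to a function.
\item Section \ref{sec:trace} proves a trace formula for endomorphisms of degree
one of $V$.
\item Section \ref{sec:model} constructs hypersurface models and the operator
$\theta$.
\item Sections \ref{sec:bloch} and \ref{sec:dimtot}, which are independent of
each other, compute $\tr(\theta)$.
\item Section \ref{sec:proof} compares the two answers.
\end{itemize}

\section{Preliminaries and notation}\label{sec:prelim}

This section fixes conventions, states the results that we quote, and introduces
two elementary constructions: traces of degree one and the Kummer operator.

\subsection{\texorpdfstring{$\ell$}{l}-adic sheaves}

\sssec{}
Schemes are of finite type over $S$, products are taken over $S$, and functors
are derived. Put $\Lambda=\bbQ_\ell$. We trivialize $\bbZ_\ell(1)$ on $S$ and
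omit Tate twists. We write $\sD(Y)$ for the category of constructible
$\Lambda$-complexes on $Y$, with its six operations \cite{sga4,sga4h,BS}. We view
it as a stable $\infty$-category, so that cones are functorial. Functors between
such categories are exact and $\Lambda$-linear.

The complex $\omega_Y$ is the $!$-pullback of $\Lambda_S$ to $Y$, and $G_Y$ is
the $*$-pullback of $G\in\sD(S)$. Objects of $\sD(\eta)$ are regarded as
complexes of representations of $I$, and $j:\eta\to S$ is the inclusion. The
Kummer class of a unit $f$ on $Y$ is $\kappa(f)\in\uH^1(Y,\Lambda)$.

\sssec{}
Both sides of Theorem \ref{thm:main} are additive over connected components, so
we assume that $X$ has pure relative dimension $d$, and we set $n=d+1$. We put
$q=\operatorname{char}k$ if this is positive, and $q=1$ otherwise.

The symbol $\pm$ denotes a sign determined by $d$ and by the conventions for
shifts and cones. It never depends on $X$ or on auxiliary choices. These signs
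are fixed all at once in Section \ref{sec:proof}.

\sssec{}\label{sssec:quoted}
Besides base change, duality, homotopy invariance and the formal properties of
cycle classes, we use the following facts.
\begin{itemize}
\item[(P)] \emph{Purity} (\cite{fujiwara}, see also \cite[\S1]{SS}). If
$i:D\to Y$ is a regular divisor in a regular scheme, then
$\cl(D):\Lambda[-2]\to i^!\Lambda$ is invertible. If $Y$ is regular and flat over
$S$ of relative dimension $m$, the trace map gives $\Lambda[2m]\simeq\omega_Y$.
\item[(D)] \emph{Duality for $I$.} The $\ell$-cohomological dimension of $I$ is
one, $\uH^1(I,\Lambda)=\Lambda\cdot\kappa(\pi)$, and $\RG(I,N)$ is dual to
$\RG(I,N^\vee)[1]$ for $N\in\sD(\eta)$. This holds because $I$ is an extension of
$\bbZ_\ell(1)$ by a profinite group of order prime to $\ell$.
\item[(M)] \emph{The monodromy theorem} (\cite[Exp.~I]{sga7},
\cite[6.3.2]{berthelot}). For $Y$ of finite type over $K$, an open subgroup of
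$I$ acts unipotently on $\uH^*_c(Y_{\bar\eta},\Lambda)$.
\item[(J)] \emph{The Jouanolou--Thomason lemma} (\cite[Proposition 4.4]{weibel}).
Over a scheme with an ample family of line bundles, for instance a regular
separated noetherian scheme, there is a torsor under a vector bundle whose total
space is affine.
\item[(L)] \emph{Lifting} (\cite[Tag 07M5]{stacks}). Let $T$ be a closed
subscheme of an affine scheme $Y$. Every vector bundle on $T$ extends to some
affine \'etale neighbourhood of $T$, that is, to an affine \'etale $Y'\to Y$ with
$Y'\times_YT\simeq T$.
\end{itemize}

\subsection{Localized Chern classes}

The next lemma is standard. We write $\Th$ for the Thom class of a vector bundle.

\begin{lem}\label{lem:chern}
Let $Y$ be regular and flat over $S$. Let $y:\cL\to\cE$ be a map from a line
bundle to a vector bundle of rank $n$, whose zero scheme $T$ is supported in
$Y_s$. Then the cycle class of $c^Y_{n,T}(\coker y)\cap[Y]$ in
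$\uH^{2n}_T(Y,\Lambda)$ is $y^*\Th(\cE\otimes\cL^{-1})$.
\end{lem}

\begin{proof}
Let $b:Y'\to Y$ be the blow-up of $T$, with exceptional divisor $E$. The section
$y$ extends to a subbundle $\cO(E)\subseteq b^*(\cE\otimes\cL^{-1})$. Call the
quotient $\cF$. The Whitney and projection formulas for localized Chern classes
(\cite[\S1]{bloch}, \cite[\S2.3]{KS}) give
\begin{equation}\label{eq:blowup}
  c^Y_{n,T}(\coker y)\cap[Y]=b_*\big(c_{n-1}(\cF)\cap[E]\big).
\end{equation}
In cohomology, the Whitney formula gives
$b^*y^*\Th(\cE\otimes\cL^{-1})=c_{n-1}(\cF)\cup\cl(E)$ in $\uH^{2n}_E(Y',\Lambda)$.
Capping with $[Y']$ and pushing forward, we get the class of \eqref{eq:blowup}.
\end{proof}

\subsection{Traces of degree one}\label{ssec:traces}

\sssec{}
Let $N\in\sD(\eta)$. A morphism $\beta:N\to N[1]$ is a class in
$\uH^1(I,N^\vee\otimes N)$, and evaluation sends it to an element
$\tr(\beta)\in\uH^1(I,\Lambda)$. This trace commutes with restriction to open
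subgroups of $I$. It satisfies $\tr(\alpha\beta)=\tr(\beta\alpha)$ for
$\alpha:N'\to N$ and $\beta:N\to N'[1]$.

\sssec{}
An \emph{operator} on a functor $F$ is a natural transformation
$\vartheta:F\to F[1]$. Suppose that $F$ is defined on a full stable subcategory
of $\sD(\eta)$ and that $F\simeq\RHom_I(N,-)$ for some $N$ in this subcategory.
By the Yoneda lemma, $\vartheta$ acts on $\uH^0F$ by precomposition with
$\beta=\vartheta(\id_N)$. We set $\tr(\vartheta):=\tr(\beta)$.

Another identification of $F$ replaces $\beta$ by a conjugate. Thus
$\tr(\vartheta)$ depends only on the isomorphism class of the pair
$(F,\vartheta)$. The same definitions apply over a finite extension of $K$.

\subsection{The Kummer operator}

\sssec{}
Let $u:\bbG_{m,S}\to\bbA^1_S$ be the inclusion and put $\cK=u_*\Lambda$. The
Kummer class of the coordinate induces a morphism $\kappa:\cK\to\cK[1]$. For a
function $f:Y\to\bbA^1_S$ with zero locus $i:Y_0\to Y$, and for $\cG\in\sD(Y)$,
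we define
$$
  C_f(\cG):=i^!(f^*\cK\otimes\cG)\in\sD(Y_0).
$$
Then $\kappa$ induces an operator on $C_f$, the \emph{Kummer operator}. The
functor $C_f$ commutes with proper pushforward. For any $\phi:Y'\to Y$ there is a
base change map $\phi^*C_f(\cG)\to C_{f\phi}(\phi^*\cG)$. Both are compatible
with $\kappa$.

\sssec{}
The triangle $\Lambda\to\cK\to0_*\Lambda[-1]$ gives a triangle
\begin{equation}\label{eq:C}
  i^!\cG\to C_f(\cG)\xto{\res}i^*\cG[-1].
\end{equation}
Its connecting map $i^*\cG[-2]\to i^!\cG$ is multiplication by
$\pm\cl(\operatorname{div}f)$. Since the coefficients are rational, (P) gives:
\begin{equation}\label{eq:vanish}
  C_f(\Lambda)=0\quad\text{if $Y$ is regular and $(Y_0)_{\mathrm{red}}$ is a
  regular divisor.}
\end{equation}

\sssec{}\label{sssec:loc}
Suppose that $C_f(\cG)$ is supported on a closed subset $T\subseteq Y_0$. We
define $\loc:\uH^m_{Y_0}(Y,\cG)\to\uH^m_T(Y_0,\cG)$ as the composition
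$$
  \uH^m_{Y_0}(Y,\cG)\to\uH^m_{Y_0}(Y,f^*\cK\otimes\cG)
  \xto{\kappa}\uH^{m+1}_{Y_0}(Y,f^*\cK\otimes\cG)
  \xleftarrow{\ \simeq\ }\uH^{m+1}_{T}(Y,f^*\cK\otimes\cG)
  \xto{\res}\uH^m_T(Y_0,\cG).
$$
Each arrow commutes with pullback in cohomology with supports. Hence $\loc$ is
\emph{functorial}: it commutes with the pullback defined by a morphism
$\phi:Y'\to Y$ and a map $\phi^*\cG\to\cG'$, provided that the chosen support $T'$
for $C_{f\phi}(\cG')$ contains $\phi^{-1}(T)$.

\section{A trace formula for vanishing cycles}\label{sec:trace}

Here we describe the functor corepresented by $V$. We then express the trace of
any operator on this functor as the degree of a class supported on $Z$.

\subsection{The functor corepresented by vanishing cycles}

\sssec{}\label{sssec:Def}
For an $S$-scheme $Y$ and $\cG\in\sD(Y)$, put
$$
  \Def_X(\cG):=\cone\big(\omega_X\boxtimes\cG\to\pr_Y^!\cG\big)\in\sD(X\times Y).
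$$
Poincar\'e duality and the base change theorems give the following properties.
\begin{enumerate}
\item $\Def_X(\cG)$ is supported on $Z\times Y$. If $\rho:\tX\to X$ is smooth of
relative dimension $r$, then $\Def_{\tX}(\cG)=\rho^*\Def_X(\cG)[2r]$.
\item $\Def_X(\Lambda_Y)=0$ if $Y$ is smooth over $S$.
\item For $\phi:Y\to Y'$ there is a natural map
$\Def_X(\phi_*\cG)\to(\id\times\phi)_*\Def_X(\cG)$. It is invertible if $\phi$ is
proper on the support of $\cG$.
\end{enumerate}
Taking $Y=S$, we define a functor on $\sD(S)$ by
$$
  F(G):=\RG\big(Z,\Def_X(G)\big).
$$

\sssec{}\label{sssec:Phi}
For $G\in\sD(S)$, let $\Phi G=\cone(G_s\to G_{\bar\eta})\in\sD(\eta)$. Since
$G_s=\RG(S,G)$, there is a natural triangle
$G_s\otimes\Lambda_S\to G\to j_!\Phi G$. A functor on $\sD(S)$ that kills
$\Lambda_S$ therefore inverts $G\to j_!\Phi G$. We may regard it, together with
its operators, as a functor on $\sD(\eta)$ by restricting along $j_!$. This
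applies to $F$.

\begin{lem}\label{lem:corep}
There is an isomorphism $F(j_!N)\simeq\RHom_I(V,N)$, natural in $N\in\sD(\eta)$.
\end{lem}

\begin{proof}
As $p^*j_!N$ vanishes on $Z$, we have $F(j_!N)=\RG(Z,(p^!j_!N)|_Z)$. The dual of
$p^!j_!N$ with respect to $\omega_X$ is $p^*j_*N^\vee$. Since $Z$ is proper and
$\omega_s=\Lambda[-2]$, we get
$$
  F(j_!N)^\vee\simeq\RG_Z(X,p^*j_*N^\vee)[2].
$$
By the localization triangle, the $!$-restriction of $p^*j_*N^\vee$ to $X_s$ is
the fiber of $\RG(I,N^\vee)\to\RG(I,\Psi\otimes N^\vee)$, where $\Psi$ is the
complex of nearby cycles. This fiber is $\RG(I,\Phi\otimes N^\vee)[-1]$, which is
supported on $Z$. So $F(j_!N)^\vee\simeq\RG(I,V\otimes N^\vee)[1]$, and we
conclude by (D).
\end{proof}

\subsection{The trace formula}

\sssec{}
By the lemma, every operator on $F$ has a trace. To compute it, put
$M=p_!\Lambda$ and consider:
\begin{itemize}
\item the class $\epsilon\in\uH^0F(M)$ of the unit $\Lambda\to p^!M$;
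\item the connecting map $\partial:\uH^1F(M)\to\uH^2_Z(X,\omega_X\otimes p^*M)$;
\item the morphism $\ev:p^*M\to p^*p_*\Lambda\to\Lambda$;
\item the pushforward $\deg:\uH^2_Z(X,\omega_X)\to\uH^2_s(S,\Lambda)=\Lambda$,
which exists because $Z$ is proper. It sends the class of a zero-cycle to its
degree.
\end{itemize}

\begin{prop}\label{prop:lefschetz}
The complex $V$ is a direct summand of $\Phi M$. For every operator $\vartheta$
on $F$,
$$
  \tr(\vartheta)=\pm\deg\big(\ev\partial\vartheta(\epsilon)\big)\cdot\kappa(\pi).
$$
\end{prop}

\begin{proof}
We first prove a formula on $S$ and then cut out the contribution of $Z$.

\sssec*{Step 1: the formula on $S$}
For $G,G'\in\sD(S)$, put $G^\vee=\sHom(G,\Lambda)$ and
$$
  H(G,G'):=\RG\Big(S,\cone\big(G^\vee\otimes G'\to\sHom(G,G')\big)\Big).
$$
This vanishes if $G$ or $G'$ is constant. Also
$H(j_!N,j_!N')=\RHom_I(N,N')$, since $\RG(S,j_!-)=0$. By Section
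\ref{sssec:Phi} we obtain $H(G,G')\simeq\RHom_I(\Phi G,\Phi G')$, and the class
of $\id_G$ corresponds to $\id_{\Phi G}$.

The cone above is supported at $s$. So the connecting map and evaluation give a
linear form
$$
  \mathrm{T}_G:\uH^1H(G,G)\to\uH^2_s(S,G^\vee\otimes G)\to\uH^2_s(S,\Lambda)=\Lambda.
$$
We claim that
\begin{equation}\label{eq:onS}
  \tr(\beta)=\pm\mathrm{T}_G(\beta)\,\kappa(\pi)
  \qquad\text{for all }\beta:\Phi G\to\Phi G[1].
\end{equation}
For $\alpha:G\to G'$ and $x\in\uH^1H(G',G)$ we have
$\mathrm{T}_G(x\alpha)=\mathrm{T}_{G'}(\alpha x)$, by naturality of evaluation.
Applying this to $G\to j_!\Phi G$ reduces the claim to $G=j_!N$. In that case
$G^\vee\otimes G\to\sHom(G,G)$ is the map
$j_!(N^\vee\otimes N)\to j_*(N^\vee\otimes N)$. Thus $\mathrm{T}_G$ is, up to
sign, $\tr$ followed by the boundary isomorphism
$\uH^1(\eta,\Lambda)\to\uH^2_s(S,\Lambda)$. This proves \eqref{eq:onS}.

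\sssec*{Step 2: the retraction}
We have $M^\vee=p_*\omega_X$ and $\sHom(M,G)=p_*p^!G$. The projection formula and
the map $p_!\to p_*$ give a commutative diagram
$$
\begin{tikzcd}
  p_!(\omega_X\otimes p^*G)\arrow[r]\arrow[d]
  & p_*\omega_X\otimes G\arrow[r]\arrow[d]
  & p_*(\omega_X\otimes p^*G)\arrow[d]\\
  p_!p^!G\arrow[r] & p_*p^!G\arrow[r,equal] & p_*p^!G.
\end{tikzcd}
$$
Taking vertical cones and global sections, we get natural maps
$$
  F(G)\xto{\ \mathrm{in}\ }H(M,G)\xto{\ \mathrm{out}\ }F(G).
$$
Their composition is the identity, because $\Def_X(G)$ has proper support. By the
Yoneda lemma, $\mathrm{out}$ and $\mathrm{in}$ are given by precomposition with
morphisms $\alpha:V\to\Phi M$ and $\alpha':\Phi M\to V$, and
$\alpha'\alpha=\id$. This is the first assertion.

\sssec*{Step 3: the trace}
Let $\beta:V\to V[1]$ correspond to $\vartheta$. Since
$\mathrm{out}(\id_M)=\epsilon$, we have
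$\mathrm{in}\,\vartheta(\epsilon)=\alpha\beta\alpha'$. By \eqref{eq:onS},
$$
  \tr(\vartheta)=\tr(\alpha\beta\alpha')
  =\pm\mathrm{T}_M\big(\mathrm{in}\,\vartheta(\epsilon)\big)\,\kappa(\pi).
$$
The evaluation $p_*\omega_X\otimes p_!\Lambda\to\Lambda$ is the cup product
followed by the counit $p_!\omega_X\to\Lambda$. Its restriction to
$p_!\omega_X\otimes M=p_!(\omega_X\otimes p^*M)$ is therefore $\ev$ followed by
the counit. The left square of the diagram now gives
$\mathrm{T}_M\circ\mathrm{in}=\deg\circ\ev\circ\,\partial$.
\end{proof}

\section{Hypersurface models and the operator \texorpdfstring{$\theta$}{theta}}
\label{sec:model}

In this section we present $X$ near $Z$, up to an affine bundle, as a
hypersurface with a normalized equation. The Kummer operator of that equation
then acts on $F$.

\subsection{Hypersurface models}

\begin{defn}
A \emph{hypersurface model} of $X$ consists of an integer $r\geq0$ and:
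\begin{itemize}
\item a smooth affine $S$-scheme $P$ of relative dimension $n+r$, with an
effective Cartier divisor $\tX\subseteq P$;
\item a smooth $S$-morphism $\rho:\tX\to X$ of relative dimension $r$, such that
$\tZ:=\rho^{-1}(Z)\to Z$ is a torsor under a vector bundle;
\item a function $\varphi$ on $P$ with divisor $q\tX$, such that
\begin{equation}\label{eq:normal}
  \varphi\equiv\pi^q\pmod{\fm_z^{q+1}}\qquad\text{at every closed point }z\in\tZ.
\end{equation}
\end{itemize}
\end{defn}

\begin{lem}\label{lem:model}
Hypersurface models exist.
\end{lem}

\begin{proof}
By (J), there is a torsor $X'\to X$ under a vector bundle, of some rank $r$, with
$X'$ affine. Let $\tZ$ be the preimage of $Z$. Embed $X'$ in $\bbA^m_S$ with
ideal $\cI$, and let $\cC$ be the restriction to $\tZ$ of the conormal bundle.

\sssec*{Step 1: a line bundle}
Let $z\in\tZ$ be a closed point, with maximal ideal $\fm_z$ in $\bbA^m_S$. As
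$X'$ is regular, the fiber $\cC(z)$ injects into $\fm_z/\fm_z^2$. The
differential $\fm_z/\fm_z^2\to\Omega^1_{\bbA^m/S}(z)$ has kernel $k\pi$. It is
not injective on $\cC(z)$, because $X'$ is not smooth at $z$. Since $\tZ$ is
reduced, the kernel of $\cC\to\Omega^1_{\bbA^m/S}|_{\tZ}$ is thus a line
subbundle $\cL$ with fibers $\cL(z)=k\pi$.

\sssec*{Step 2: a trivialization of $\cL^{\otimes q}$}
We claim that the vectors $\pi^{\otimes q}\in\cL(z)^{\otimes q}$ are the values
of a section. Let $f\in\cI$ lift a section of $\cL$, and write
$f\equiv w(z)\pi\pmod{\fm_z^2}$ with $w(z)\in k$. It is enough to show that $w^q$
is a regular function on $\tZ$, for then the sections $f^{\otimes q}/w^q$ glue.
Note that $w(z)$ is the residue of $f(\tilde z)/\pi$, for any lift
$\tilde z\in A^m$ of $z$.

If $\operatorname{char}k=0$, then $A=k[[\pi]]$. Writing $f=f_0+\pi f_1$ with
$f_0$ defined over $k$, we get $w=f_1|_{\tZ}$.

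Otherwise, write $f=\sum_\alpha a_\alpha^qx^\alpha+\pi f_1$, using that $k$ is
perfect. Choose $\tilde z=(y_1^q,\dots,y_m^q)$ and put
$b_\alpha=a_\alpha y^\alpha$. Then
$$
  f(\tilde z)=\Big(\sum_\alpha b_\alpha\Big)^q+qR\big((b_\alpha)_\alpha\big)
  +\pi f_1(\tilde z)
$$
for a fixed polynomial $R$ with integer coefficients. Both $f(\tilde z)$ and $q$
lie in $\pi A$. Hence so does $\sum b_\alpha$, and the first term lies in
$\pi^2A$. It follows that $w(z)$ is a fixed polynomial in the $q$-th roots of the
coordinates of $z$. So $w^q$ is regular.

\sssec*{Step 3: the smooth scheme}
As $\tZ$ is affine, we can write $\cC=\cL\oplus\cC'$. By (L), $\cC'$ extends to a
vector bundle $\cE$ on an affine \'etale neighbourhood $U$ of $\tZ$ in
$\bbA^m_S$. Lift $\cC'\to\cC$ to a map $\cE\to\cI\cO_U$. Let $P\subseteq U$ be
defined by its image, and let $\tX\subseteq P$ be the preimage of $X'$ in $U$.

The differential is injective on the fibers of $\cC'$. By the Jacobian criterion,
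$P$ is smooth of relative dimension $n+r$ along $\tZ$. Near $\tZ$, the ideal of
$\tX$ in $P$ is invertible, and its restriction to $\tZ$ is $\cL$. Lift the
section of Step 2 to an element $\varphi$ of the $q$-th power of this ideal. It
satisfies \eqref{eq:normal}. It remains to replace $P$ by a small enough affine
open neighbourhood of $\tZ$.
\end{proof}

\subsection{The operator}

\sssec{}
Fix a hypersurface model for the rest of the paper, and let $i:\tX\to P$ be the
inclusion. Let $G\in\sD(S)$. By Poincar\'e duality for $\rho$ and for $P\to S$,
the pullback to $\tX$ of $\omega_X\otimes p^*G\to p^!G$ is
$$
  \cl(\tX):i^*G_P[2n-2]\to i^!G_P[2n].
$$
Since $\operatorname{div}\varphi=q\tX$, comparison with \eqref{eq:C} gives a
natural isomorphism
\begin{equation}\label{eq:DefC}
  \rho^*\Def_X(G)\simeq C_\varphi(G_P)[2n].
\end{equation}
It identifies $p^!G\to\Def_X(G)$ with the first arrow of \eqref{eq:C}, and
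$\Def_X(G)\to\omega_X\otimes p^*G[1]$ with $\pm q\res$.

\begin{defn}
By homotopy invariance for $\tZ\to Z$, the isomorphism \eqref{eq:DefC} induces
\begin{equation}\label{eq:FC}
  F(G)\simeq\RG\big(\tZ,C_\varphi(G_P)\big)[2n].
\end{equation}
We denote by $\theta$ the operator on $F$ that corresponds to the Kummer
operator.
\end{defn}

\section{The trace of \texorpdfstring{$\theta$}{theta} and the Bloch number}
\label{sec:bloch}

We now evaluate the trace formula for $\theta$, using only the functoriality of
$\loc$.

\begin{prop}\label{prop:bloch}
There is a constant $\gamma_n\in\Lambda$, depending only on $n$, $k$ and $\ell$,
such that
$$
  \tr(\theta)=\pm q\,\gamma_n\Bl(X/S)\cdot\kappa(\pi).
$$
\end{prop}

\begin{proof}
Let $\tilde\epsilon\in\uH^{2n}_{\tX}(P,M_P)=\uH^0(\tX,\rho^*p^!M)$ be the
pullback of the unit. By \eqref{eq:DefC}, the complex $C_\varphi(M_P)$ is
supported on $\tZ$ and
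$\rho^*\partial\theta(\epsilon)=\pm q\loc(\tilde\epsilon)$. The map
$\rho^*:\uH^{2n}_Z(X,\Lambda)\to\uH^{2n}_{\tZ}(\tX,\Lambda)$ is bijective. By
Proposition \ref{prop:lefschetz}, it is thus enough to prove that
\begin{equation}\label{eq:goal}
  \ev\loc(\tilde\epsilon)
  =\gamma_n\,\rho^*\cl\big(c^X_{n,Z}(\Omega^1_{X/S})\cap[X]\big).
\end{equation}

\sssec*{Step 1: passing to the product}
Let $Y=P\times\tX$, a regular affine scheme, and view $\varphi$ as a function on
$Y$. Its zero locus is $Y_0=\tX\times\tX$, up to nilpotents. By
\eqref{eq:vanish}, $C_\varphi(\Lambda_Y)$ is supported on $T=\tZ\times\tX$. The
closed subscheme $D=\tX\times_X\tX$ of $Y_0$ is smooth over the second factor and
has codimension $n$ in $Y$. Let $\delta:\tX\to D$ be the diagonal.

Pull $\tilde\epsilon$ back to $Y$ and apply the map $M_Y\to\Lambda$ given by
$\ev$ on the second factor. We claim that the result is
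$\cl(D)\in\uH^{2n}_{Y_0}(Y,\Lambda)$. By Poincar\'e duality for
$\pr_2:Y\to\tX$, classes in this group are morphisms
$\pr_{2!}\Lambda_{Y_0}[2r]\to\Lambda$. Ours is the trace along
$\rho\times\id:\tX\times\tX\to X\times\tX$, followed by restriction to the graph
of $\rho$. Traces commute with base change, so this is also restriction to $D$
followed by the trace along $D\to\tX$. The latter morphism is $\cl(D)$
\cite[Cycle, \S2.3]{sga4h}. Functoriality of $\loc$ now gives
$$
  \ev\loc(\tilde\epsilon)=\delta^*\loc\big(\cl(D)\big).
$$

\sssec*{Step 2: equations for $D$}
By (L), after replacing $Y$ by an affine \'etale neighbourhood of $D$, the
conormal bundle of $D$ extends to a bundle $\cE$ of rank $n$ on $Y$. After
shrinking $Y$, this identification lifts to a map $x:\cE\to\cO_Y$ whose image is
the ideal of $D$. Let $\cL$ now denote the pullback of $\cO_P(-\tX)$ to $Y$. As
$D\subseteq Y_0$ and $Y$ is affine, the inclusion $\cL\to\cO_Y$ factors as
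$x\circ y$ for some $y:\cL\to\cE$.

The conormal sheaf of $D$ in $\tX\times\tX$ is the pullback of $\Omega^1_{X/S}$.
Hence $y|_D$ vanishes exactly on $D\cap T$, and we have a resolution
\begin{equation}\label{eq:resolution}
  0\to\delta^*\cL\xto{\ y\ }\delta^*\cE\to\rho^*\Omega^1_{X/S}\to0.
\end{equation}

\sssec*{Step 3: the universal case}
Let $\bbV\to Y$ be the total space of $\cE^\vee\oplus(\cE\otimes\cL^{-1})$, with
tautological sections $\xi$ and $\zeta$. Regard $\varphi$ as a trivialization of
$\cL^{\otimes q}$. Then $\psi=\varphi\cdot\langle\xi,\zeta\rangle^q$ is a
function on $\bbV$. The section $(x,y):Y\to\bbV$ pulls $\psi$ back to the
function $\varphi$, and $\cl\{\xi=0\}$ back to $\cl(D)$. The preimage of the zero
section is $D\cap T$.

Away from the zero section, the quadric $\langle\xi,\zeta\rangle=0$ is smooth over
$Y$. By \eqref{eq:vanish}, $C_\psi(\Lambda)$ is supported on the zero section. So
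the class
$$
  \loc\big(\cl\{\xi=0\}\big)\big|_{\xi=0}
$$
is defined. It is a class of degree $2n$ on the total space of
$\cE\otimes\cL^{-1}$, supported on the zero section. It therefore equals
$\gamma\cdot\Th(\cE\otimes\cL^{-1})$ for a locally constant function $\gamma$ on
$Y$.

By functoriality, the value of $\gamma$ at a closed point of $Y_s$ can be
computed on the fiber of $\bbV$. In suitable coordinates, this fiber is
$\bbA^{2n}_k$ with the function $(\sum\xi_i\zeta_i)^q$. So $\gamma$ is equal
along $Y_s$ to a constant $\gamma_n$ that depends only on $n$, $k$ and $\ell$.
Pulling back along $(x,y)$ and $\delta$, we get
$$
  \delta^*\loc\big(\cl(D)\big)=\gamma_n\,\delta^*y^*\Th(\cE\otimes\cL^{-1}).
$$
Localized Chern classes and cycle classes commute with smooth pullback. Thus
Lemma \ref{lem:chern}, applied to \eqref{eq:resolution}, gives \eqref{eq:goal}.
\end{proof}

\section{The trace of \texorpdfstring{$\theta$}{theta} and the total dimension}
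\label{sec:dimtot}

This section contains the second computation, whose result is the following.

\begin{prop}\label{prop:dimtot}
We have $\tr(\theta)=\pm q\dimtot(V)\cdot\kappa(\pi)$.
\end{prop}

\subsection{Unipotent test objects}

\sssec{}
By Proposition \ref{prop:lefschetz}, $V$ is a summand of
$\Phi M=\cone(\RG_c(X_s,\Lambda)\to\RG_c(X_{\bar\eta},\Lambda))$. By (M), there
is a finite Galois extension $L/K$ whose absolute Galois group $I_L$ acts
unipotently on $\uH^*(V)$. We may assume that $e=[L:K]$ is at least $2$. Let
$\varpi$ be a uniformizer of $L$ and put
$$
  g(t)=\pi\prod_{\sigma\in\Gal(L/K)}\Big(1-\frac{t}{\sigma\varpi}\Big).
$$
Since $L/K$ is totally ramified, $g$ is a unit multiple of the Eisenstein
polynomial of $\varpi$. So $g$ defines the divisor $S'=\Spec\cO_L$ in
$Q=\Spec A[t]$, and
\begin{equation}\label{eq:g}
  g(0)=\pi,\qquad g\equiv\pi\pmod{(\pi,t)^2}.
\end{equation}

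\sssec{}\label{sssec:U}
Let $\sU\subseteq\sD(\bbG_{m,S})$ be the stable subcategory generated by
$\Lambda$. The point $\varpi:\Spec L\to\bbG_{m,S}$ induces an isomorphism
$\RG(\bbG_{m,S},\Lambda)\simeq\RG(I_L,\Lambda)$. Hence pullback along $\varpi$
identifies $\sU$ with the category of complexes of representations of $I_L$ with
unipotent cohomology. In particular, the restriction $V_L$ of $V$ belongs to
$\sU$.

For $J\in\sU$, consider the extension by zero $u_!J$ on $Q$. We use two of its
properties.
\begin{enumerate}
\item It lies in the stable subcategory generated by $\Lambda_Q$ and
$\Lambda_{\{t=0\}}$.
\item The pushforward to $S$ of $(u_!J)|_{S'}$ is $j_!\Ind J$, where $\Ind$
denotes induction from $I_L$ to $I$.
\end{enumerate}

\subsection{The pencil}

\sssec{}
On $P\times Q$, consider the function $h=\varphi-g^q$ and the closed subschemes
$$
  B_0=\tX\times Q,\qquad B_1=P\times S',\qquad W=B_0\cap B_1,\qquad
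  T=\tZ\times\{0\}\subseteq W.
$$
For a scheme $B$ over $P\times Q$, let $T_B$ be the preimage of $T$, and define a
functor on $\sU$ by
$$
  F_B(J):=\RG\big(T_B,C_h(u_!J|_B)\big)[2n].
$$
It carries the Kummer operator, and the pair $(F_B,\kappa)$ is contravariant in
$B$. The next lemma is the main point of the proof.

\begin{lem}\label{lem:pencil}
The pairs $(F_{B_0},\kappa)$ and $(F_{B_1},\kappa)$ are isomorphic.
\end{lem}

\begin{proof}
Locally on $P$, choose an equation $f$ of $\tX$ and write $\varphi=vf^q$, with
$v$ a unit. The blow-up of $P\times Q$ along $W$ is given by $bf=ag$, where
$[a:b]\in\bbP^1$. On it, the divisor of $h$ is the sum of $q$ times the
exceptional divisor and of the divisor $va^q=b^q$. Let $B$ be the complement of
the latter. Locally,
$$
  B=\{\,bf=ag,\ \ va^q\neq b^q\,\}\subseteq P\times Q\times\bbP^1.
$$
The zero locus of $h$ on $B$ is, up to nilpotents, the exceptional divisor
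$i:E\to B$, which is a smooth curve over $W$. The divisors $a=0$ and $b=0$ of $B$
are copies of $B_0$ and $B_1$, and each meets $E$ in a section of $E\to W$.

Let $\iota:B'\to B$ be one of these two divisors. We show that the restriction
$F_B\to F_{B'}$ is invertible. By Section \ref{sssec:U}(1), we may replace $u_!J$
by $\Lambda_Q$ or by $\Lambda_{\{t=0\}}$. We treat $\Lambda_Q$. The other case is
the same argument with $(Q,g,S')$ replaced by its restriction $(S,\pi,s)$ to
$t=0$.

\sssec*{Step 1: $B$ is regular along $T_B$}
Take a closed point $(z,0,[a_0:b_0])$ of $T_B$. Since $\tX$ is regular but not
smooth at $z$, we can choose $f$ with $f\equiv\pi\pmod{\fm_z^2}$. Then $v(z)=1$
by \eqref{eq:normal}, so $a_0\neq b_0$. By \eqref{eq:g}, the equation $bf-ag$ is
congruent to $(b_0-a_0)\pi$ modulo the square of the maximal ideal of the point.
This class is nonzero, since $P\times Q\times\bbP^1$ is smooth over $S$.

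We now shrink $B$ to a regular open neighbourhood of $T_B$. By (P), the complex
$i^!\Lambda$ is a shift of $\omega_E$. In particular, it is pulled back from $W$.

\sssec*{Step 2: homotopy invariance}
By Step 1 and \eqref{eq:C}, the restriction of $C_h(\Lambda_B)$ to $T_B$ is an
extension of two complexes pulled back from $T$. Locally on $T$, and after the
universal homeomorphism that adjoins $v^{1/q}$, the projection $T_B\to T$ is an
affine line. As $T_{B'}$ is a section of it, the restriction
$$
  \RG\big(T_B,C_h(\Lambda_B)\big)\to\RG\big(T_{B'},\iota^*C_h(\Lambda_B)\big)
$$
is invertible.

\sssec*{Step 3: base change}
It remains to see that $\iota^*C_h(\Lambda_B)\to C_h(\Lambda_{B'})$ is
invertible. By \eqref{eq:C}, this means that the formation of $i^!\Lambda$
commutes with $\iota^*$. Write $j_B:B\smallsetminus E\to B$ for the inclusion. By
the localization triangle, we must show that $\iota^*j_{B*}\Lambda$ is a direct
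image from $B'\smallsetminus E$.

The class of the divisor $B'$ gives a natural transformation
$\iota^*\to\iota^![2]$. It is invertible on $\Lambda$ by (P), since $B$ and $B'$
are regular. It is invertible on $i_*i^!\Lambda$ by Poincar\'e duality for the
smooth curve $E\to W$, since $B'\cap E$ is a section and $i^!\Lambda$ comes from
$W$. Hence it is invertible on the cone $j_{B*}\Lambda$ of
$i_*i^!\Lambda\to\Lambda$. Finally, $\iota^!j_{B*}\Lambda$ is a direct image from
$B'\smallsetminus E$, because $\iota^!$ commutes with direct images.
\end{proof}

\subsection{The two ends of the pencil}

\sssec{}\label{sssec:end1}
On $B_1$ we have $h=\varphi$. Push forward along the finite morphism $B_1\to P$.
By Section \ref{sssec:U}(2), \eqref{eq:FC} and Lemma \ref{lem:corep},
$$
  F_{B_1}(J)\simeq F(j_!\Ind J)\simeq\RHom_I(V,\Ind J)\simeq\RHom_{I_L}(V_L,J),
$$
and $\kappa$ corresponds to $\theta$. So the trace of $(F_{B_1},\kappa)$ is the
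restriction of $\tr(\theta)$ to $I_L$.

\sssec{}\label{sssec:nu}
On $B_0$ we have $h=-g^q$, which is pulled back from $Q$. Put
$$
  \cA_J:=(-g^q)^*\cK\otimes u_!J\in\sD(Q),
$$
and let $p_Q:Q\to S$ be the projection. Checking on the generators of Section
\ref{sssec:U}(1), we get $C_{-g^q}(u_!J)=0$ from \eqref{eq:vanish}. In other
words, $\cA_J$ is the direct image of its restriction to $Q\smallsetminus S'$,
where it equals $u_!J$.

We also have $p_{Q*}u_!J=0$, as this holds for $J=\Lambda$. The triangle
$u_!J\to\cA_J\to(u_!J)|_{S'}[-1]$ then gives $p_{Q*}\cA_J[1]\simeq j_!\Ind J$.
Thus $\kappa:\cA_J\to\cA_J[1]$ induces an operator
$$
  \nu_J:\Ind J\to\Ind J[1],
$$
whose definition does not involve $X$.

\begin{lem}\label{lem:end0}
There is a natural isomorphism $F_{B_0}(J)\simeq\RHom_I(V,\Ind J)$ under which
$\kappa$ is composition with $\pm\nu_J$.
\end{lem}

\begin{proof}
By Section \ref{sssec:Def}, $\Def_{\tX}$ kills $\Lambda_Q$ and
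$\Lambda_{\{t=0\}}$, hence $u_!J$. So $\Def_{\tX}(\cA_J)$ is supported on
$(\tZ\times Q)\cap W$, which is $T$ as a set. Apply $!$-restriction to $W$ to the
triangle
$$
  \pr_Q^*\cA_J[2d+2r]\to\pr_Q^!\cA_J\to\Def_{\tX}(\cA_J).
$$
The middle term vanishes, because the $!$-restriction of $\cA_J$ to $S'$ does.
Therefore
$$
  C_h(u_!J|_{B_0})[2n]\simeq\Def_{\tX}(\cA_J)[1-2r].
$$
The complex $\cA_J$ is built from $\Lambda_Q$ and from complexes whose support is
finite over $S$. On these, the map of Section \ref{sssec:Def}(3) for $p_Q$ is
invertible; for $\Lambda_Q$, both sides are zero. Taking global sections, we
obtain
$$
  F_{B_0}(J)\simeq\RG\big(\tX,\Def_{\tX}(p_{Q*}\cA_J)\big)[1-2r]
  \simeq F(p_{Q*}\cA_J[1])\simeq\RHom_I(V,\Ind J).
$$
Each step is natural with respect to the morphism $\kappa:\cA_J\to\cA_J[1]$. This
identifies the operator.
\end{proof}

\sssec{}
Let $N\in\sD(\eta)$ be such that $N_L\in\sU$. Using the unit and the counit of
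the adjunction between restriction and $\Ind$, define
$$
  \mu_N:N_L\to(\Ind N_L)_L\xto{\ \nu\ }(\Ind N_L)_L[1]\to N_L[1].
$$
By Lemma \ref{lem:end0}, the trace of $(F_{B_0},\kappa)$ is $\pm\tr(\mu_V)$.
Isomorphic pairs have the same trace. So Lemma \ref{lem:pencil} and Section
\ref{sssec:end1} give
\begin{equation}\label{eq:transfer}
  \tr(\theta)|_{I_L}=\pm\tr(\mu_V)\in\uH^1(I_L,\Lambda).
\end{equation}

\subsection{The Swan character}

\sssec{}
Let $\dt$ be the sum of the regular character and the Swan character of
$\Gal(L/K)$:
$$
  \dt(\sigma)=-v_L\Big(1-\frac{\sigma\varpi}{\varpi}\Big)\quad(\sigma\neq1),
  \qquad\dt(1)=e-\sum_{\sigma\neq1}\dt(\sigma).
$$
For a representation $N$ of $\Gal(L/K)$, the definition of the Swan conductor
reads
\begin{equation}\label{eq:swan}
  e\cdot\dimtot(N)=\sum_\sigma\dt(\sigma)\Tr(\sigma\mid N).
\end{equation}
The representation $\Ind\Lambda$ is the space of functions on the roots of $g$.
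Let $[\sigma]$ be the indicator function of $\sigma\varpi$.

\begin{lem}\label{lem:steinberg}
In $\uH^1(I_L,\Ind\Lambda)$, we have
$$
  \nu_\Lambda[\sigma]=\pm q\,\kappa(\varpi)\sum_\tau\dt(\sigma^{-1}\tau)\,[\tau].
$$
\end{lem}

\begin{proof}
Let $U$ be the complement of the roots of $g$ in $\bbA^1_L$. By Section
\ref{sssec:nu}, $\uH^m(I_L,\Ind\Lambda)$ is the cohomology in degree $m+1$ of $U$
relative to the point $t=0$. As this point is rational, that group is the kernel
of $\uH^{m+1}(U,\Lambda)\to\uH^{m+1}(\{0\},\Lambda)$. Up to sign, $\nu_\Lambda$
is cup product with $\kappa(-g^q)=q\kappa(g)$. Taking residues, we see that
$[\sigma]$ corresponds to
$$
  \lambda_\sigma:=\kappa\Big(1-\frac{t}{\sigma\varpi}\Big),
$$
up to a nonzero factor independent of $\sigma$.

For $c\in L^\times$ we have $\kappa(c)=v_L(c)\kappa(\varpi)$, since
$\cO_L^\times$ is $\ell$-divisible. In particular,
$\kappa(g)=e\kappa(\varpi)+\sum_\tau\lambda_\tau$. For $\tau\neq\sigma$, consider
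the two units
$$
  \frac{\tau\varpi-t}{\tau\varpi-\sigma\varpi},\qquad
  \frac{\sigma\varpi-t}{\sigma\varpi-\tau\varpi}
$$
on $U$. Their Kummer classes are $\lambda_\tau+\dt(\sigma^{-1}\tau)\kappa(\varpi)$
and $\lambda_\sigma+\dt(\sigma^{-1}\tau)\kappa(\varpi)$. The two units add up to
$1$, so the product of these classes is zero. This is the Steinberg relation,
which follows from $\uH^2(\bbA^1_S\smallsetminus\{0,1\},\Lambda)=0$. Classes of
degree one anticommute, so we get
$$
  \lambda_\tau\lambda_\sigma
  =\dt(\sigma^{-1}\tau)\,\kappa(\varpi)\,(\lambda_\tau-\lambda_\sigma).
$$
Summing over $\tau\neq\sigma$ and using $\lambda_\sigma^2=0$, we find
$\kappa(g)\lambda_\sigma=\kappa(\varpi)\sum_\tau\dt(\sigma^{-1}\tau)\lambda_\tau$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:dimtot}]
Restriction to $I_L$ sends $\kappa(\pi)$ to $e\kappa(\varpi)\neq0$. By
\eqref{eq:transfer}, it is enough to show that
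\begin{equation}\label{eq:mu}
  \tr(\mu_N)=\pm q\,e\dimtot(N)\,\kappa(\varpi)
\end{equation}
for every $N\in\sD(\eta)$ with $N_L\in\sU$.

By (D), $N$ is the direct sum of its shifted cohomology groups. Since $\mu$ is a
transformation of exact $\Lambda$-linear functors, we may assume that $N$ is a
representation. The fiber of $\mu_N$ is then an extension of $N_L$ by itself,
functorial in $N$. Given a subrepresentation $N'\subseteq N$, choose a linear
splitting of the extension for $N'$ and extend it to one for $N$. The resulting
cocycle for $\mu_N$ preserves $N'$, so that
$\tr(\mu_N)=\tr(\mu_{N'})+\tr(\mu_{N/N'})$. The total dimension is additive as
well, so we may assume that $N$ is irreducible. The normal subgroup $I_L$ has
nonzero invariants in $N$, hence acts trivially.

Now $\Ind N_L=N\otimes\Ind\Lambda$, where $I$ acts only on the second factor, and
$\nu_{N_L}=\id\otimes\nu_\Lambda$. The unit sends $x\in N$ to
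$\sum_\sigma\sigma^{-1}x\otimes[\sigma]$, and the counit takes the coefficient of
$[1]$. Lemma \ref{lem:steinberg} gives
$$
  \mu_N=\pm q\,\kappa(\varpi)\sum_\sigma\dt(\sigma^{-1})\,\sigma^{-1}.
$$
Taking the trace and using \eqref{eq:swan}, we obtain \eqref{eq:mu}.
\end{proof}

\section{Proof of the generalized Bloch conductor formula}\label{sec:proof}

It remains to compare the two computations and to find one constant.

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:model} and Propositions \ref{prop:bloch} and \ref{prop:dimtot},
there is a constant $c\in\bbQ_\ell$, depending only on $S$, $\ell$ and $d$, such
that
$$
  \dimtot(V)=c\cdot\Bl(X/S)
$$
for every $X$ of pure relative dimension $d$ as in Section \ref{sssec:hyp}.

To find $c$, take $X=\bbP^d_{A'}$, where $A'=A[\pi^{1/\ell}]$. The special fiber
has the cohomology of $\bbP^d$. The geometric generic fiber consists of $\ell$
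copies of $\bbP^d$, and $I$ acts tamely on its cohomology. Hence
$$
  \dimtot(V)=(\ell-1)(d+1).
$$
On the other hand, $\Omega^1_{X/S}$ is the cokernel of
$(\pi^{(\ell-1)/\ell},0):\cO_X\to\cO_X\oplus\Omega^1_{X/A'}$. By
\eqref{eq:blowup},
$$
  \Bl(X/S)=(-1)^{d+1}(\ell-1)\deg c_d(\Omega^1_{\bbP^d_k})=-(\ell-1)(d+1).
$$
Thus $c=-1$, and $\Bl(X/S)=-\dimtot(V)$ for every $X$.
\end{proof}

\end{document}
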